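\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}

\title[Gibbs measure of the two-dimensional smectic]{Gibbs measure of the two-dimensional smectic:\\ KPZ limit and failure of Hooke's law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct the Gibbs measure of the nonlinear smectic energy
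\[
\iint \tfrac12\big(u_t-\tfrac12u_x^2\big)^2+\tfrac18u_{xx}^2
\]
on an $L\times T$ torus. As the torus grows with $L=o(T^{3/2})$, in particular at any fixed aspect ratio, the measure converges to the law of the stationary KPZ equation. This establishes, for periodic boundary conditions, the correspondence found by Golubovi\'c and Wang in 1992. We also show that a small compressive stress $s$ produces a strain of exact order $s^{2/3}$, so that Hooke's law fails.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{A Gibbs measure for fluctuating layers}

Let $\T_L=\R/L\Z$ and $L,T\ge4$. A two-dimensional smectic without dislocations is a stack of curves, described by their displacement $u(t,x)$ from a straight stack. Both variables are spatial: $x\in\T_L$ runs along the layers and $t$ runs across them. In suitable units the elastic energy is
\begin{equation}\label{energy}
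H(u)=\int_0^T\!\!\int_{\T_L}\tfrac12\big(u_t-\tfrac12u_x^2\big)^2+\tfrac18u_{xx}^2\,dx\,dt .
\end{equation}
The nonlinearity is forced by the invariance of the material under small rotations. We take periodic boundary conditions and let the total thickness fluctuate:
\begin{equation}\label{bc}
u(t+T,x)=u(t,x)+\Delta,\qquad \Delta\in\R\ \text{ free}.
\end{equation}
Fields that differ by a constant are identified.

To give a meaning to $e^{-H(u)}du$, let $\{e_k\}$, $k\in\frac{2\pi}L\Z$, be the real trigonometric basis of $L^2(\T_L)$. Let $\Pi_N$ be the projection onto $|k|\le N$, and put
\[
b_N(u)=\tfrac12\Pi_N(u_x^2-a_N),\qquad a_N=L^{-1}\#\{k:0<|k|\le N\}.
\]
The Wick constant $a_N$ only adds a multiple of $t$ to $u$. It fixes the reference spacing of the layers.

Let $\gamma^N$ be the Gaussian measure on fields $u=\Pi_Nu$ satisfying \eqref{bc} with energy $\iint\frac12u_t^2+\frac18u_{xx}^2$. Its nonzero modes are periodic Ornstein--Uhlenbeck processes and its zero mode is a Brownian motion. Expanding the square in \eqref{energy}, we define
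\begin{equation}\label{QN}
dQ^N_{L,T}\ \propto\ \exp\Big(\int_0^T\langle b_N(u),\circ\, du\rangle-\frac12\int_0^T\|b_N(u)\|_{L^2}^2\,dt\Big)\,d\gamma^N .
\end{equation}

Let $\xi$ be space-time white noise on $\R_+\times\R$. Let $\mathcal Z$ solve $\mathcal Z_t=\frac12\mathcal Z_{xx}+\mathcal Z\xi$, where $\log\mathcal Z(0,\cdot)$ is an independent two-sided Brownian motion. Then
\[
h(t,x)=\log\mathcal Z(t,x)+\frac t{24}
\]
is the centered stationary solution of the Kardar--Parisi--Zhang (KPZ) equation. We take thermodynamic limits along arbitrary sequences with
\begin{equation}\label{regime}
L\to\infty,\qquad L/T^{3/2}\to0 .
\end{equation}

\begin{theorem}\label{thm1}
\textup{(i)} The measures $Q^N_{L,T}$ are normalizable. As $N\to\infty$ they converge weakly in $C([0,T];\mathcal D'(\T_L))$ to a translation invariant probability measure $Q=Q_{L,T}$ on continuous fields satisfying \eqref{bc}.

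\textup{(ii)} In the limit \eqref{regime}, the finite dimensional distributions of $u(t,x)-u(0,0)$, $t\ge0$, $x\in\R$, under $Q_{L,T}$ converge to those of $h$. The first absolute moments converge as well. Moreover, for each $\kappa>0$,
\begin{equation}\label{order}
\limsup\ \E_Q\big|\Pi_\kappa u_x(0,0)\big|^2\le\kappa/\pi .
\end{equation}
\end{theorem}

The random variable $h(t,0)$ has variance of order $t^{2/3}$ \cite{BQS}, and $(t/2)^{-1/3}h(t,0)$ converges to the Baik--Rains law \cite{BCFV}. Thus displacements in the infinite smectic grow like $|x|^{1/2}$ along the layers and like $t^{1/3}$ across them, with non-Gaussian statistics. By \eqref{order}, the tilt averaged over a length $\kappa^{-1}$ vanishes as $\kappa\to0$, so the layers have long-range orientational order.

The formal reason for the theorem is an identity. For smooth $u$ satisfying \eqref{bc},
\begin{equation}\label{square}
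H(u)=\frac12\iint\xi^2,\qquad \xi:=u_t-\tfrac12u_{xx}-\tfrac12u_x^2 .
\end{equation}
For an initial value problem the map $u\mapsto\xi$ has constant Jacobian, and $\xi$ is white noise. On a torus the Jacobian depends on $u$, and the first layer depends on all of $\xi$. These effects cannot simply be discarded. For the harmonic energy the analogue of \eqref{square} holds, and yet the analogue of Theorem \ref{thm1} (ii) is false on square tori; see Section \ref{sec:rem}.

The main difficulty is to bound the partition function from below. It is the trace $Z$ of an operator that is not self-adjoint, so spectral theory does not rule out cancellation. We prove that an event $A$ depending only on $\xi$ restricted to $\theta\le t\le T-\theta$, where $0<\theta\le\min(T/2,L^2)$, satisfies
\begin{equation}\label{key}
\frac{\theta}{6L^2}\,e^{-CL/\sqrt\theta}\,\PP(A)^2\ \le\ Z\,Q(A)\ \le\ e^{CL/\sqrt\theta}\,\PP(A)^{1/2}.
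\end{equation}
Here $\xi$ is white noise under $\PP$. The lower bound comes from the maximum principle, which makes the derivative of a return map a stochastic matrix.

\subsection{Smectics and the KPZ equation}

Grinstein and Pelcovits \cite{GrP} predicted that thermal fluctuations destroy linear elasticity in smectics. Golubovi\'c and Wang \cite{GW1,GW2} related the two-dimensional model to the KPZ equation by formal functional integration and read off its exponents. Their correspondence was later applied to incompressible flocks \cite{CLT}. Mathematical work on \eqref{energy} has dealt with the deterministic variational problem, for example in \cite{NY}. We know of no earlier construction of the Gibbs measure, and of no earlier proof of its thermodynamic limit or of its anomalous elasticity.

We use the identification of the Galerkin limit of the KPZ equation by Gubinelli--Jara and Gubinelli--Perkowski \cite{GJ,GP}. The change of variables \eqref{square} is of the kind studied by Parisi and Sourlas \cite{PS}. Passing from a small entropy per unit length to local equilibrium goes back to Guo, Papanicolaou and Varadhan \cite{GPV}.

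\subsection{Failure of Hooke's law}

A compressive stress $s>0$ adds $s\iint u_t=sL\Delta$ to the energy. Define
\[
\Lambda_{L,T}(s)=\frac1{LT}\log\E_Q\,e^{-sL\Delta},\qquad
\epsilon_{L,T}(s)=-\frac{\E_Q[\Delta\,e^{-sL\Delta}]}{T\,\E_Q[e^{-sL\Delta}]} .
\]
These are the decrease of the free energy per unit area and the mean compressive strain. Hooke's law would make the strain proportional to $s$.

\begin{theorem}\label{thm2}
There are $c,C,s_0>0$ such that, for $0<s\le s_0$ and in the limit \eqref{regime},
\begin{align}
c\,s^{5/3}&\le\liminf\Lambda_{L,T}(s)\le\limsup\Lambda_{L,T}(s)\le C s^{5/3},\label{free}\\
c\,s^{2/3}&\le\liminf\epsilon_{L,T}(s)\le\limsup\epsilon_{L,T}(s)\le C s^{2/3}.\label{strain}
\end{align}
\end{theorem}

These exponents agree with the scaling in \cite{GW1,GW2}. The exponent $5/3$ is Legendre dual to the large deviation exponent $5/2$ found by Derrida and Lebowitz \cite{DL} for the exclusion process on a ring. Brunet and Derrida \cite{BD} gave a replica computation for the KPZ equation on a ring. Those works concern the initial value problem with $T\to\infty$ first. Theorem \ref{thm2} concerns the periodic Gibbs measure and includes $L=T$.

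\medskip
Section \ref{sec:pre} collects facts about the stochastic heat equation and writes \eqref{QN} as a trace. Section \ref{sec:thm1} proves Theorem \ref{thm1} assuming the lower bound in \eqref{key}, which is proved in Section \ref{sec:jac}. Sections \ref{sec:up} and \ref{sec:low} contain the two halves of Theorem \ref{thm2}. Constants $c,C$ are absolute and may change from line to line.

\section{The heat equation and the transfer operator}\label{sec:pre}

\subsection{The stochastic heat equation}

For $4\le L\le\infty$, let $\xi$ be white noise on $\R_+\times\T_L$, extended periodically to the line. Write the fundamental solution of $\mathcal Z_t=\frac12\mathcal Z_{xx}+\mathcal Z\xi$ on the line as
\[
G_L(r,x;t,y)=q_{t-r}(y-x)\,z_L(r,x;t,y),
\]
where $q$ is the heat kernel. Put $g_t(x)=\int_\R G_L(0,x;t,y)\,dy$. We use the following standard facts; see \cite{BC,MN,AKQ,AJRS} and, for periodic noise, \cite{GK}.

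\begin{itemize}
\item[(a)] The function $z_L$ is continuous and positive, with mean one. Its law is invariant under translations and shears. Its positive and negative moments are bounded uniformly in $L$ when $t-r$ is bounded. For $m\ge2$ we have $\E g_t(x)^m\le2^me^{Cm^3t}$. The process $g_t(\cdot)$ has the law of the flat solution $\int G_L(0,x;t,\cdot)\,dx$.

\item[(b)] For $R\le L/2$, the fundamental solution $G^R$ killed outside $(-R,R)$ depends only on the noise in that strip. It is positive in the strip and $G^R\le G_L$. On the line, $G^R\uparrow G_\infty$. As $L\to\infty$, the variable $z_L(0,0;t,0)$ converges in law to its analogue on the line. So does the flat solution, locally uniformly in both variables.

\item[(c)] These solutions are limits in probability of Feynman--Kac expectations in a discretized noise. Hence their logarithms are joint limits of convex nondecreasing functions of finitely many independent Gaussians. In particular, the Harris--FKG inequality applies to them.
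\end{itemize}

The next lemma is a form of the small deviation inequality of Paouris and Valettas \cite{PV}, with their proof.

\begin{lemma}\label{lem:convex}
Let $X$ be a limit in law of convex functions of Gaussian vectors. Then $\E e^{-sX}<\infty$ for all $s\ge0$. If $\Var X=\sigma^2<\infty$, then
\[
\log\E e^{-sX}\le-s\,\E X+s\sigma+\pi s^2\sigma^2 .
\]
\end{lemma}

\begin{proof}
Write $X=\psi(\zeta)$ in law, with $\zeta$ standard Gaussian and $\psi$ nondecreasing. For a convex function of a Gaussian vector, Ehrhard's inequality says that $\psi$ is convex. This property passes to limits in law, because quantile functions converge almost everywhere.

Thus $\psi(\zeta)\ge\psi(0)+\psi'(0+)\zeta$, which gives $\log\E e^{-sX}\le-s\psi(0)+\frac12s^2\psi'(0+)^2$. Since $\psi(0)$ is a median, $\E|X-\psi(0)|\le\sigma$. Therefore $\psi(0)\ge\E X-\sigma$ and $\psi'(0+)/\sqrt{2\pi}\le\sigma$.
\end{proof}

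Let $c_L=\frac1{24}+\frac1{2L}$. For continuous periodic initial data set
\begin{equation}\label{CH}
u(t,y)=c_Lt+\log\int_\R G_L(0,x;t,y)\,e^{u(0,x)}dx .
\end{equation}
From now on $v_t$ denotes the slope $\partial_xu(t,\cdot)$, and $\hat v_k=\langle v,e_k\rangle$. We write $\PP_v$ for the law of \eqref{CH} when $v_0=v$.

Let $\mu$ be mean zero white noise on $\T_L$, so that the $\hat v_k$, $k\ne0$, are independent standard Gaussians. The measure $\mu$ is invariant. Under $\PP=\int\PP_v\,\mu(dv)$ the increments of $u$ have mean zero, because the Lyapunov exponent of the periodic equation is $-c_L$ \cite[Section 2]{GK}.

For a bounded function $F$ of $u|_{[0,b]}$, define operators on $L^2(\mu)$ by
\[
P_bf(v)=\E_vf(v_b),\qquad M^b_Ff(v)=\E_v[F\,f(v_b)].
\]
Since $|M^b_Ff|^2\le\E_v[F^2]\,P_b(f^2)$,
\begin{equation}\label{opnorm}
\|M^b_F\|\le\sup_v\,(\E_vF^2)^{1/2}.
\end{equation}

\subsection{The truncated measure as a trace}

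Consider the diffusion
\begin{equation}\label{galerkin}
du=\big(\tfrac12u_{xx}+b_N(u)\big)dt+\Pi_N\,dW,
\end{equation}
where $W$ is a cylindrical Wiener process. The vector field $b_N$ is divergence free, because $\sum_{|k|\le N}e_k^2$ is constant. Also $\langle b_N(u),u_{xx}\rangle=0$. The generator of the slope is $S+A_N$, where
\[
S=\sum_{k\neq0}\frac{k^2}2(\partial_k^2-\hat v_k\partial_k),\qquad
\cE(f):=\langle f,-Sf\rangle=\sum_{k\ne0}\frac{k^2}2\|\partial_kf\|_{L^2(\mu)}^2 .
\]
The vector field $A_N$ preserves volume and $\|v\|_{L^2}$. Hence \eqref{galerkin} does not explode, and $e^{tA_N}$ is unitary on $L^2(\mu)$. We define $P^N_b$ and $M^{N,b}_F$ for \eqref{galerkin} as above. They act on $L^2(\mu)$ by first averaging over the modes $|k|>N$.

\begin{proposition}[\cite{GJ,GP}]\label{prop:GP}
Fix $L$ and $b$. The solution of \eqref{galerkin} with $v_0$ distributed as $\Pi_N\mu$ converges in law in $C([0,b];\mathcal D'(\T_L))$ to $\PP$.
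\end{proposition}

Indeed, \cite{GJ} gives tightness and shows that limits of the slope are energy solutions. The martingale estimate used there also gives
\[
\E\sup_{t\le b}\Big|\int_0^t\sum_{M<|k|\le N}(\hat v_k^2-1)\,dr\Big|^2\le Cb\sum_{|k|>M}k^{-2},
\]
so the spatial mean of $u$ converges jointly with the slope. By \cite[Sections 2.2--2.3]{GP}, the limit is the Cole--Hopf solution plus a deterministic multiple of $t$. The spatial mean is centered and bounded in $L^2$, so this multiple is $c_Lt$.

Since $b_N$ is divergence free, the Stratonovich integral in \eqref{QN} equals the It\^o integral. Since $\langle b_N,u_{xx}\rangle=0$, the exponential in \eqref{QN} is the Girsanov density of \eqref{galerkin} with respect to its linear part. Let $p^N_t$ be the transition density of the slope with respect to $\mu$. Girsanov's formula for bridges, applied with killing outside a ball whose radius then tends to infinity, gives
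\[
Q^N:=Q^N_{L,T}\ \propto\ \int\mu(dv)\,p^N_T(v,v)\,\PP^N_v(\,\cdot\mid v_T=v).
\]
Consequently, for bounded $F$ depending on $u|_{[0,b]}$ with $0<b<T$,
\begin{equation}\label{traceN}
Z_N\,\E_{Q^N}F=\Tr\big(M^{N,b}_FP^N_{T-b}\big),\qquad Z_N=\Tr P^N_T .
\end{equation}
The next lemma shows that these traces are finite. Put
\begin{equation}\label{D}
D(t)=\Tr e^{tS}=\prod_{k\ne0}\big(1-e^{-tk^2/2}\big)^{-1}\le e^{CL/\sqrt t}.
\end{equation}
The inequality follows by comparing $\log D(t)$ with an integral. We write $\|\cdot\|_{(p)}$ for the Schatten norms.

\begin{lemma}\label{lem:schatten}
For $t>0$,
\begin{equation}\label{schatten}
\|P^N_t\|_{(2)}^2\le D(2t),\quad \|P^N_t\|_{(1)}\le D(t),\quad
\|(-S)^{1/2}P^N_t\|_{(2)}^2\le \frac{D(t)}t .
\end{equation}
The same bounds hold for $(P^N_t)^*$, $P_t$ and $P_t^*$, and $P^N_t\to P_t$ in trace norm. If $V$ is a function of $\Pi_Nv$ that is bounded below, then
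\begin{equation}\label{FK}
Z_N\,\E_{Q^N}e^{\int_0^TV(v_t)dt}\le D(T/2)\,e^{T\lambda(V)},
\end{equation}
where $\lambda(V)=\sup\{\int Vf^2d\mu-\frac12\cE(f):\|f\|_{L^2(\mu)}=1\}$.
\end{lemma}

\begin{proof}
We work on the modes $|k|\le N$. First, $C_c^\infty$ is a core for $S+A_N$. To see this, let $f\in L^2(\mu)$ solve $(1-S+A_N)f=0$ weakly. Then $f$ is smooth by ellipticity. Test the equation with $\chi_R^2f$, where $\chi_R$ is a radial cutoff at radius $R$. Since $A_N\chi_R=0$, we get $\|\chi_Rf\|^2\le C_NR^{-2}\|f\|^2$, so $f=0$.

We may therefore use Trotter's formula, as in the matrix inequality of Cohen \cite{Co}. By H\"older's inequality for Schatten norms,
\[
\big\|(e^{tS/n}e^{tA_N/n})^n\big\|_{(2)}\le\|e^{tS/n}\|_{(2n)}^n\le D(2t)^{1/2}.
\]
Letting $n\to\infty$ gives the first bound in \eqref{schatten}. The second follows from $P^N_t=(P^N_{t/2})^2$.

For bounded $V$, split the generator into $S/2$, $S/2+V$ and $A_N$. The same argument gives $\|e^{t(S+A_N+V)}\|_{(2)}^2\le D(t)e^{2t\lambda(V)}$. The left side of \eqref{FK} is the trace of the square of this operator at $t=T/2$. This proves \eqref{FK} for bounded $V$, and monotone convergence gives the general case.

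Next, sum the identity $\frac d{dr}\|P^N_rf\|^2=-2\cE(P^N_rf)$ over an orthonormal basis:
\[
\int_{t/2}^t\|(-S)^{1/2}P^N_r\|_{(2)}^2\,dr\le\tfrac12D(t).
\]
The integrand is nonincreasing, because $P^N_{r+r'}=P^N_rP^N_{r'}$ and $\|P^N_{r'}\|\le1$. This gives the third bound. For the adjoints, replace $A_N$ by $-A_N$.

By Proposition \ref{prop:GP}, $P^N_t\to P_t$ in the weak operator topology. The spectral projection of $-S$ onto $[0,M]$ has finite rank. By the third bound, inserting it on both sides of $P_t^N$ changes this operator by $O(M^{-1/2})$ in $\|\cdot\|_{(2)}$, uniformly in $N$. Thus the convergence holds in $\|\cdot\|_{(2)}$, and then in trace norm by the semigroup property. The bounds pass to the limit.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec:thm1}

We assume the following proposition, which is proved in Section \ref{sec:jac}.

\begin{proposition}\label{prop:lower}
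Let $0<\theta\le\min(T/2,L^2)$, and let $A$ be an event depending only on the noise in $[\theta,T-\theta]\times\T_L$. Then $M^T_{\ind_A}$ is of trace class, and
\[
\Tr M^T_{\ind_A}\ \ge\ \frac{\theta\,\PP(A)^2}{6L^2D(\theta)} .
\]
\end{proposition}

Take $A$ to be the sure event and $\theta=\min(T/2,L^2)$. We find that $Z:=\Tr P_T$ is positive and that
\begin{equation}\label{K}
\cK:=\log\frac{D(T/2)}Z\le C\Big(\frac L{\sqrt T}+\log L\Big).
\end{equation}
Note that $\cK\ge0$ by \eqref{schatten}. Under \eqref{regime}, $\cK=o(L)$ and $\cK=o(T)$.

\subsection{Removing the cutoff}

Let $F$ be a bounded continuous function of $u|_{[0,b]}$, with $0<b<T$. By Proposition \ref{prop:GP}, the uniformly bounded operators $M^{N,b}_F$ converge weakly to $M^b_F$. By Lemma \ref{lem:schatten}, $Z_N\to Z$ and the traces in \eqref{traceN} converge. So the restrictions of $Q^N$ to $[0,b]$ converge weakly for each $b<T$.

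The measures $Q^N$ are translation invariant, so they are tight on all of $[0,T]$. Hence they converge to a translation invariant measure $Q$, which is determined by
\begin{equation}\label{trace}
Z\,\E_QF=\Tr(M^b_FP_{T-b})=\E\big[F\,p_{T-b}(v_b,v_0)\big].
\end{equation}
Here $p_t$ is the kernel of $P_t$, and the formula extends to bounded measurable $F$. In particular $Q\ll\PP$ on every interval of length less than $T$. Thus $u$ is continuous $Q$-almost surely, which proves part (i).

Under $\PP$, the noise is a measurable function of $u$: one integrates $\mathcal Z^{-1}$ against $d\mathcal Z-\frac12\mathcal Z_{xx}dt$, where $\mathcal Z=e^{u-c_Lt}$. So $\xi$ is also defined under $Q$, and \eqref{CH} holds $Q$-almost surely for $t<T$.

For $A$ as in Proposition \ref{prop:lower}, cyclicity of the trace and translation invariance give $\Tr M^T_{\ind_A}=Z\,Q(A)$. This is the lower bound in \eqref{key}. The upper bound follows from \eqref{opnorm}, \eqref{schatten} and \eqref{trace}. In the same way, if $F\ge0$ depends on $u|_{[0,T/2]}$, then
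\begin{equation}\label{dom}
\E_QF\le e^{\cK}\sup_v\,(\E_vF^2)^{1/2}.
\end{equation}
This is an operator version of the Cauchy--Schwarz domination used for quartic Gibbs measures in, for example, \cite[Section 3]{OQV}.

\subsection{The thickness of the stack}

Let
\[
Y_t=\log\int_{\T_L}e^{u(t,x)}dx-\log\int_{\T_L}e^{u(0,x)}dx .
\]
If $\nu$ is the probability measure on $\T_L$ proportional to $e^{u(0,x)}dx$, then \eqref{CH} gives
\begin{equation}\label{Yg}
e^{Y_t}=e^{c_Lt}\int g_t\,d\nu .
\end{equation}

\begin{lemma}\label{lem:growth}
For $t\ge1$ and $0<a\le1$, we have $\sup_v\E_ve^{aY_t}\le\exp(Ca\sqrt L+Ca^2t)$.
\end{lemma}

\begin{proof}
By \eqref{Yg}, $Y_t\le c_Lt+\max\log g_t$. By (a), we may replace $g_t$ by the flat solution when taking expectations. Comparing the flat and the stationary solution in \eqref{CH}, we get
\[
\E_vY_t\le\E\big[\max u(t,\cdot)-\min u(0,\cdot)\big]\le C\sqrt L .
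\]
The last step holds because, under $\PP$, both profiles are Brownian bridges up to a constant, and the increment of the spatial mean is centered.

For the fluctuations we use the martingale method for polymers, as in \cite{CSY}. Divide $[0,t]$ into intervals $I_j$ with lengths in $[1,2]$. Let $Y^{(j)}$ be $Y_t$ with the noise switched off during $I_j$. Then $e^{Y_t-Y^{(j)}}$ is an average of values of $z_L$ across $I_j$, with respect to a probability measure that is independent of the noise in $I_j$. By (a) and Jensen's inequality, the conditional expectations of $e^{\pm(Y_t-Y^{(j)})}$, given the noise outside $I_j$, are at most $C$.

Let $\E^{(j)}$ denote conditioning on the noise in $I_1,\dots,I_j$. The martingale differences of $Y_t$ are $d_j=(\E^{(j)}-\E^{(j-1)})(Y_t-Y^{(j)})$. Thus $\E^{(j-1)}e^{|d_j|}\le C$, and so $\E^{(j-1)}e^{ad_j}\le e^{Ca^2}$. Multiplying over $j$ finishes the proof.
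\end{proof}

Under $Q$ we have $\Delta=Y_T$, so $\E_Q\Delta=2\E_QY_{T/2}$. Apply \eqref{dom} to $F=e^{aY_{T/2}/2}$ and use Jensen's inequality. This gives $\E_Q\Delta\le C(\cK/a+\sqrt L+aT)$. Since $a$ can be arbitrarily small,
\begin{equation}\label{thick}
\limsup\ T^{-1}\E_Q\Delta\le0
\end{equation}
in the limit \eqref{regime}.

\subsection{The entropy per unit length}

We write $\mathcal H(\cdot\,|\,\cdot)$ for relative entropy. The nonlinearity enters the next lemma in an essential way: a macroscopic tilt would thicken the stack, and \eqref{thick} forbids this.

\begin{lemma}\label{lem:entropy}
In the limit \eqref{regime}, the bound \eqref{order} holds, and the restrictions of $Q$ and $\PP$ to $[0,T/2]$ satisfy $\mathcal H(Q\,|\,\PP)=o(L)$.
\end{lemma}

\begin{proof}
\emph{Step 1: Fisher information.}
Let $f^2d\mu$, with $f\ge0$, be the law of $v_0$ under $Q^N$. Put $\cK_N=\log(D(T/2)/Z_N)$, so that $\cK_N\to\cK$. By \eqref{FK}, Jensen's inequality and translation invariance,
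\[
\int Vf^2d\mu-\lambda(V)\le\cK_N/T
\]
for bounded continuous $V$. The Fisher information is convex and lower semicontinuous, so it is the Legendre transform of $\lambda$. Thus
\begin{equation}\label{fisher}
\cE(f)\le2\cK_N/T .
\end{equation}

\emph{Step 2: the tilt.}
The spatial mean of \eqref{galerkin} shows that, under $Q^N$,
\begin{equation}\label{mean}
\Delta=\sqrt{T/L}\,\zeta+\frac1{2L}\int_0^T\sum_{0<|k|\le N}(\hat v_k^2-1)\,dt,
\end{equation}
where $\zeta$ is a standard Gaussian independent of the slope. Gaussian integration by parts gives, whenever $\|\phi\|_{L^2(\mu)}=1$,
\begin{equation}\label{ibp}
\Big|\int(\hat v_k^2-1)\phi^2d\mu\Big|\le2\|\hat v_k\phi\|\,\|\partial_k\phi\|\le2\|\partial_k\phi\|+4\|\partial_k\phi\|^2 .
\end{equation}
Hence $\lambda\big(\eps\sum_{0<|k|\le N}(\hat v_k^2-1)\big)\le8\eps^2\sum_{k\ne0}k^{-2}$ for $0<\eps\le\frac1{32}(2\pi/L)^2$. By \eqref{FK} and \eqref{mean}, the positive part of $\Delta$ is therefore uniformly integrable as $N\to\infty$. It follows that $\limsup_N\E_{Q^N}\Delta\le\E_Q\Delta$.

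Fix $\kappa>0$ and let $L\ge2\pi/\kappa$. The first inequality in \eqref{ibp} implies $(1-\E_{Q^N}\hat v_k^2)_+\le2\|\partial_kf\|$. By Cauchy--Schwarz,
\[
\sum_{\kappa<|k|\le N}(1-\E_{Q^N}\hat v_k^2)\le C(L/\kappa)^{1/2}\cE(f)^{1/2}.
\]
Taking expectations in \eqref{mean} and using \eqref{fisher}, we obtain
\begin{equation}\label{low}
\limsup_{N\to\infty}\frac1L\sum_{0<|k|\le\kappa}\E_{Q^N}\hat v_k^2\le\frac\kappa\pi+\frac{2\E_Q\Delta}T+C\Big(\frac{\cK}{\kappa LT}\Big)^{1/2}.
\end{equation}
Now \eqref{order} follows from \eqref{thick}, Fatou's lemma and translation invariance.

\emph{Step 3: the entropy of one layer.}
For the standard Gaussian measure on $\R$ we have $\Ent(\phi^2)\le2\|\phi'\|^2$. We also have, for $0<\eps\le1$,
\begin{equation}\label{dlsi}
\Ent(\phi^2)\le4\eps\|\phi'\|^2+2\|x\phi\|^2+\tfrac12\log(1/\eps)\,\|\phi\|^2 .
\end{equation}
To check this, let $\|\phi\|=1$. The corresponding Lebesgue density has Fisher information $I\le8\|\phi'\|^2+2\|x\phi\|^2$. Stam's inequality gives $\Ent(\phi^2)\le\frac12\log I+\frac12\|x\phi\|^2$, and $\log I\le\eps I+\log(1/\eps)$.

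We tensorize, using the first inequality for $|k|>\kappa$ and \eqref{dlsi} with $\eps=k^2/\kappa^2$ for $|k|\le\kappa$. Since $\sum_{0<|k|\le\kappa}\log(\kappa/|k|)\le\kappa L/\pi$,
\[
\mathcal H(f^2\mu\,|\,\mu)\le8\kappa^{-2}\cE(f)+2\sum_{0<|k|\le\kappa}\E_{Q^N}\hat v_k^2+\frac{\kappa L}\pi .
\]
Let $N\to\infty$ and use lower semicontinuity of the entropy, together with \eqref{thick}, \eqref{fisher} and \eqref{low}. The law $Q_0$ of $v_0$ under $Q$ then satisfies $\limsup L^{-1}\mathcal H(Q_0\,|\,\mu)\le3\kappa/\pi$. As $\kappa$ is arbitrary, $\mathcal H(Q_0\,|\,\mu)=o(L)$.

\emph{Step 4: the entropy of the noise.}
Let $\varrho$ be the density of $Q(\cdot\,|\,v_0)$ with respect to $\PP_{v_0}$ on $[0,T/2]$. By \eqref{dom}, $\E_Q\varrho^{1/2}\le e^{\cK}$, and so $\E_Q\log\varrho\le2\cK$. Therefore $\mathcal H(Q\,|\,\PP)\le\mathcal H(Q_0\,|\,\mu)+2\cK=o(L)$.
\end{proof}

\subsection{Identification of the limit}

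Fix $b,R>0$ and normalize $u(0,0)=0$. Under both $\PP$ and $Q$, adjoin an independent standard Gaussian $\zeta$ and put $w=v_0+\zeta L^{-1/2}$. Under $\PP$, the fields $w$ and $\xi$ are independent white noises on $\T_L$ and on $[0,b]\times\T_L$. Their restrictions to $\lfloor L/2R\rfloor$ disjoint arcs of length $2R$ are thus independent.

Relative entropy with respect to a product measure is superadditive, and $Q$ is translation invariant. By Lemma \ref{lem:entropy}, the laws of $(w,\xi)$ restricted to $|x|<R$, $t\le b$, therefore satisfy
\begin{equation}\label{local}
\mathcal H_{R,b}(Q\,|\,\PP)\le\frac{o(L)}{\lfloor L/2R\rfloor}\longrightarrow0 .
\end{equation}

For $|x|<R$ and $0<t\le b$, define
\[
U_R(0,x)=\int_0^xw,\qquad
U_R(t,x)=\frac t{24}+\log\int_{-R}^RG^R(0,y;t,x)\,e^{U_R(0,y)}dy .
\]
This is a function of the restricted data. Under $\PP$ it has the law of the corresponding field $h_R$ on the line. By (b), (c) and Lemma \ref{lem:convex}, $|h_R(t,x)|$ has a finite exponential moment. By \eqref{local}, Pinsker's inequality and the entropy inequality, $U_R$ under $Q$ converges in law to $h_R$, with convergence of first moments and of first absolute moments. Also $h_R(t,x)\uparrow h(t,x)$ as $R\to\infty$, and $\E h(t,x)=0$ by \cite[Section 2.2]{GP}. So $h_R(t,x)\to h(t,x)$ in $L^1$.

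It remains to compare $u$ with $U_R$. Since $G^R\le G_L$ and $c_L\ge\frac1{24}$,
\[
u(t,x)\ge U_R(t,x)-R|\zeta|L^{-1/2}\qquad Q\text{-almost surely}.
\]
The increments of $u$ over $[0,T/2]$ have exponential moments under $\PP$, so they are $Q$-integrable by the entropy inequality. Translation invariance and \eqref{bc} then give $\E_Qu(t,x)=\frac tT\E_Q\Delta$. By \eqref{thick} and the last display,
\[
\limsup\E_Q|u(t,x)-U_R(t,x)|=\limsup\E_Q\big[u(t,x)-U_R(t,x)\big]\le-\E h_R(t,x).
\]
The right side tends to $0$ as $R\to\infty$. This proves Theorem \ref{thm1} (ii). \qed

\section{Jacobian estimate: lower bound on the trace}\label{sec:jac}

In this section we prove Proposition \ref{prop:lower}. By the Markov property,
\[
M:=M^T_{\ind_A}=P_\theta M'P_\theta\qquad\text{with }\ \|M'\|\le1 .
\]
In particular $M$ is of trace class.

For $n\ge2$, let $x_j=jL/n$, $j\in\Z/n\Z$. Let $\pi_nv$ be the step function obtained by averaging $v$ over each interval $[x_j,x_{j+1}]$. Let $E_n$ be the conditional expectation given $\pi_nv$. We identify $\pi_nv$ with the vector of heights
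\[
a=(u(x_j))_j\in\mathcal V:=\R^n/\R(1,\dots,1).
\]
Under $\mu$, the profile is $\sum_ja_j\chi_j+\beta$. Here the $\chi_j$ are the piecewise linear hat functions, which sum to one. The function $\beta$ consists of Brownian bridges between the points $x_j$ and is independent of $a$.

We show that the trace of $E_nM$ is at least of order $n^{-1}$, whereas removing $E_n$ costs only $O(n^{-2})$.

\begin{lemma}\label{lem:jac}
$\Tr(E_nM)\ge\PP(A)/n$.
\end{lemma}

\begin{proof}
For fixed $(\beta,\xi)$, the heights at time $T$ are, up to a constant,
\[
\Psi_i(a)=\log\int_\R G_L(0,x;T,x_i)\exp\Big(\sum_ja_j\chi_j(x)+\beta(x)\Big)dx .
\]
The map $\Psi$ is smooth. Its derivative $\Theta=(\partial\Psi_i/\partial a_j)$ has nonnegative entries and rows summing to one. Hence $\Psi$ acts on $\mathcal V$, and it is $1$-Lipschitz for the norm $\max a-\min a$. For $0<r<1$, the contraction principle shows that $a\mapsto a-r\Psi(a)$ is a diffeomorphism of $\mathcal V$.

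We claim that its Jacobian is at most $n$. Let $\Theta'$ be the stochastic matrix with entries $r\Theta_{ij}+(1-r)/n$. It acts on $\mathcal V$ as $r\Theta$. Since $I-\Theta'$ annihilates constants, its determinant on $\mathcal V$ is the sum of its $n$ principal minors of size $n-1$. Each minor has the form $\det(I-\Theta'')$, where $\Theta''$ has nonnegative entries and row sums less than one. Therefore
\[
0<\det(I-\Theta'')=\exp\Big(-\sum_{m\ge1}\frac{\Tr(\Theta'')^m}m\Big)\le1,
\]
and the claim follows.

Let $\mu_n$ be the Gaussian law of $a$, and let $\varphi_r$ be the Lebesgue density of $\sqrt{1-r^2}\,a$. Consider the Mehler operator
\[
\Gamma_rf(a')=\int_{\mathcal V}\varphi_r(a-ra')\,E_nf(a)\,da .
\]
Both $\Gamma_r$ and $E_nME_n$ are Hilbert--Schmidt operators on $L^2(\mu_n)$, and $E_nME_nf(a)=\E[\ind_Af(\Psi(a))]$. Multiplying their kernels and applying Tonelli's theorem,
\[
\Tr(\Gamma_rM)=\E\Big[\ind_A\int_{\mathcal V}\varphi_r\big(a-r\Psi(a)\big)\,da\Big].
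\]
Here we used that $A$ does not depend on $a$. By the claim and a change of variables, the inner integral is at least $1/n$. Finally, $\Gamma_r\to E_n$ strongly as $r\uparrow1$. Since $M$ is of trace class, the traces converge.
\end{proof}

\begin{lemma}\label{lem:err}
$|\Tr((I-E_n)M)|\le B/n^2$, where $B=L^2D(\theta)/\theta$.
\end{lemma}

\begin{proof}
Let $\nabla f=\sum_k(\partial_kf)e_k$. Apply the Gaussian Poincar\'e inequality given $\pi_nv$, and then the Poincar\'e inequality on each interval $[x_j,x_{j+1}]$. This gives
\[
\|(I-E_n)f\|^2\le\int\|(I-\pi_n)\nabla f\|_{L^2}^2d\mu\le\Big(\frac L{\pi n}\Big)^2\int\|\partial_x\nabla f\|_{L^2}^2d\mu\le\frac{L^2}{n^2}\,\cE(f).
\]
Since $I-E_n$ is an orthogonal projection, Lemma \ref{lem:schatten} yields
\[
|\Tr((I-E_n)M)|\le\|(I-E_n)P_\theta\|_{(2)}\,\|(I-E_n)P_\theta^*\|_{(2)}\le\frac B{n^2}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
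We may assume $p=\PP(A)>0$. Since $\theta\le L^2$, we have $B\ge1$. So there is an integer $n\ge2$ with $2B/p\le n\le3B/p$. By Lemmas \ref{lem:jac} and \ref{lem:err},
\[
\Tr M\ge\frac pn-\frac B{n^2}\ge\frac p{2n}\ge\frac{p^2}{6B}. \qedhere
\]
\end{proof}

\section{Convexity estimate: upper bound in Theorem \ref{thm2}}\label{sec:up}

Fix a large $\tau$, and put
\[
X(x)=\log z_L(0,x;\tau,x)+\frac\tau{24},\qquad \Xi=\int_0^LX(x)\,dx .
\]
On the line, Corwin and Ghosal \cite{CG1,CG2} proved that $\PP(|X(0)|>y\tau^{1/3})\le Ce^{-cy^{3/2}}$, uniformly in $\tau\ge\tau_0$. By (a) and (b), the moments of $X(0)$ converge as $L\to\infty$. Hence
\begin{equation}\label{six}
\|X(0)\|_{L^6}\le C\tau^{1/3}\qquad\text{for }\tau\ge\tau_0,\ L\ge L_0(\tau).
\end{equation}

\begin{lemma}\label{lem:var}
For $\tau\ge\tau_0$ and $L\ge L_0(\tau)$, we have $\E\Xi\ge-CL\tau^{1/3}$ and $\Var\Xi\le CL\tau^{4/3}$.
\end{lemma}

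\begin{proof}
The first bound is immediate from \eqref{six}. For the second, we show that $X(0)$ essentially depends on a strip of width $\tau^{2/3}$. Related path estimates on the line are in \cite{DZ}.

Let $z=z_L(0,0;\tau,0)$, and let $\mathsf P^\xi$ be the polymer measure on paths $\omega$ from $(0,0)$ to $(\tau,0)$ \cite{AKQ}. Fix $0\le r<t\le\tau$ and $a\in\R$. Define $f$ by $f(0)=0$ and $f'=a(\ind_{[r,t]}-(t-r)/\tau)$. The Cameron--Martin formula for the Brownian bridge gives
\[
\mathsf E^\xi e^{a(\omega_t-\omega_r)}=e^{\frac12\|f'\|_{L^2}^2}\,\frac{z^f}z\le e^{\frac12a^2(t-r)}\,\frac{z^f}z .
\]
Here $z^f$ is $z$ computed in the sheared noise $(t',x)\mapsto\xi(t',x+f(t'))$, so it has the law of $z$. Take $a=\pm y/\sqrt{t-r}$ and distinguish whether $\log(z^f/z)$ exceeds $y^2/4$. By \eqref{six},
\[
\E\,\mathsf P^\xi\big(|\omega_t-\omega_r|>y\sqrt{t-r}\big)\le2e^{-y^2/4}+C(\tau^{1/3}/y^2)^6 .
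\]
Thus $\E\mathsf E^\xi|\omega_t-\omega_r|^6\le C\tau(t-r)^3$. Kolmogorov's criterion gives $\E\mathsf E^\xi\max|\omega|^6\le C\tau^4$.

Let $R=\rho\tau^{2/3}\le L/2$ with $\rho\ge1$, and put $\eta=\mathsf P^\xi(\max|\omega|\ge R)$. Then $\E\eta\le C\rho^{-6}$. The variable $X(0)+\log(1-\eta)$ is a function of $G^R(0,0;\tau,0)$, so it depends only on the noise in $|x|<R$. Let $X_R$ be its truncation at the levels $\pm\rho\tau^{1/3}$. Distinguishing whether $\eta\le\frac12$, we find
\[
\|X(0)-X_R\|_{L^2}\le\frac{\|X(0)\|_{L^6}^3}{(\rho\tau^{1/3})^2}+2\|\eta\|_{L^2}+2\rho\tau^{1/3}\,\PP(\eta>\tfrac12)^{1/2}\le C\tau^{1/3}\rho^{-2}.
\]

For $|x|\le L/2$, the strips of half-width $|x|/2$ around $0$ and $x$ are disjoint in $\T_L$. Their noises are independent, so
\[
|\Cov(X(0),X(x))|\le C\tau^{2/3}\min\big(1,\tau^{4/3}x^{-2}\big).
\]
Integrating this bound proves the lemma.
\end{proof}

Let $J_t=\int_{\T_L}(u(t,x)-u(0,x))\,dx$. Jensen's inequality in \eqref{CH}, with respect to the heat kernel, gives
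\[
u(\tau,y)\ge\frac\tau{24}+\int q_\tau(y-x)\big(u(0,x)+\log z_L(0,x;\tau,y)\big)dx .
\]
On integrating over $y\in\T_L$, the initial profile drops out:
\[
J_\tau\ge\int q_\tau(a)\,\Xi_a\,da,\qquad \Xi_a=\int_0^L\Big(\log z_L(0,x;\tau,x+a)+\frac\tau{24}\Big)dx .
\]
By shear invariance each $\Xi_a$ has the law of $\Xi$. Jensen's inequality and the Markov property then give
\begin{equation}\label{Jm}
\sup_v\E_ve^{-s'J_{m\tau}}\le(\E e^{-s'\Xi})^m,\qquad s'\ge0,\ m\in\mathbb N .
\end{equation}

Now let $s$ be small and take $\tau=1/s$. By (c), Lemma \ref{lem:convex} applies to $\Xi$. With Lemma \ref{lem:var} it gives, for $s'\le6s$ and large $L$,
\begin{equation}\label{Xi}
\log\E e^{-s'\Xi}\le CLs^{2/3}+C\sqrt L\,s^{1/3}\le CLs^{2/3}.
\end{equation}

Choose $m$ so that $b=m\tau\in[T/3,T/2]$. Under $Q$, condition \eqref{bc} implies
\[
L\Delta=\frac1b\int_0^T(J_{t+b}-J_t)\,dt .
\]
Use Jensen's inequality and translation invariance, and then \eqref{dom}, \eqref{Jm} and \eqref{Xi}. We obtain
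\[
\E_Qe^{-sL\Delta}\le\E_Qe^{-s(T/b)J_b}\le\exp\big(\cK+CmLs^{2/3}\big).
\]
Since $m\le sT$ and $\cK=o(LT)$, this is the upper bound in \eqref{free}.

\section{Correlation estimate: lower bound in Theorem \ref{thm2}}\label{sec:low}

We construct an event for the noise that forces the stack to be thin, and transfer it to $Q$ by \eqref{key}.

The KPZ equation on the line with flat initial data converges, under the $1{:}2{:}3$ scaling, to the KPZ fixed point, locally uniformly \cite{QS,V,W}. In view of (a), for $L=\infty$ the process
\[
x\mapsto\tau^{-1/3}\Big(\log g_\tau(\tau^{2/3}x)+\frac\tau{24}\Big)
\]
therefore converges in law, locally uniformly, to a continuous process. The one-point law of the limit is a rescaled GOE Tracy--Widom law, which charges $(-\infty,-2)$. So there are $\eps,p>0$ such that the limit stays below $-2$ on $[0,\eps]$ with probability greater than $p$.

Fix a large $\tau$ and set
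\[
\delta=\tau^{-2/3},\qquad \theta=L^{-1}T^{-1/2},\qquad n=\lfloor T/\tau\rfloor,\qquad \tau'=\frac{T-2\theta}n .
\]
In the limit \eqref{regime} we have $\tau'\to\tau$ and $c_L\to\frac1{24}$. By (a) and (b), eventually
\[
\PP\Big(c_L\tau'+\log g_{\tau'}(x)\le-\tau^{1/3}\ \text{ for all }x\in[0,\eps\tau^{2/3}]\Big)\ge p .
\]
Cover $\T_L$ by translates of this interval. By the Harris--FKG inequality, the same bound on $g_{\tau'}$ holds on all of $\T_L$ with probability at least $\exp(-CL\tau^{-2/3})$.

Divide $[\theta,T-\theta]$ into $n$ intervals of length $\tau'$. Let $A$ be the event that this bound holds on $\T_L$ for each of them. By independence,
\[
\PP(A)\ge\exp(-C\delta^{5/2}LT).
\]
By \eqref{Yg}, on $A$ we have $Y_{T-\theta}-Y_\theta\le-n\tau^{1/3}\le-\frac34\delta T$, whatever the profile at time $\theta$.

Put $\alpha=(L/T^{3/2})^{1/2}$, which tends to $0$. Then $L/\sqrt\theta=\alpha LT$. Since $Z\le D(T)$, the lower bound in \eqref{key} gives
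\begin{equation}\label{QA}
Q(A)\ge\exp\big(-C\delta^{5/2}LT-o(LT)\big).
\end{equation}

It remains to exclude a large gain of thickness in the short interval $[T-\theta,T+\theta]$. By \eqref{Yg}, Jensen's inequality and (a),
\[
\sup_v\E_ve^{mY_{2\theta}}\le\exp(Cm+Cm^3\theta),\qquad m\ge2 .
\]
Take $m=c(\delta T/\theta)^{1/2}$ with $c$ small. Markov's inequality, \eqref{dom} and translation invariance give
\[
Q\big(Y_{T+\theta}-Y_{T-\theta}>\tfrac14\delta T\big)\le\exp\big(\cK-c(\delta T)^{3/2}\theta^{-1/2}\big)=\exp\big(\cK-c\,\delta^{3/2}LT/\alpha\big).
\]
As $\alpha\to0$, this is negligible compared with \eqref{QA}. Since $\Delta=Y_{T+\theta}-Y_\theta$, we conclude that, for every small $\delta>0$,
\[
\liminf\frac1{LT}\log Q\big(\Delta\le-\tfrac12\delta T\big)\ge-C\delta^{5/2}.
\]
Hence $\liminf\Lambda_{L,T}(s)\ge\frac12s\delta-C\delta^{5/2}$. Choosing $\delta$ to be a small multiple of $s^{2/3}$ gives the lower bound in \eqref{free}.

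Finally, $\Lambda_{L,T}$ is convex, $\Lambda_{L,T}(0)=0$, and $\epsilon_{L,T}=\Lambda_{L,T}'$. Therefore
\[
\frac{\Lambda_{L,T}(s)}s\le\epsilon_{L,T}(s)\le\frac{\Lambda_{L,T}(2s)-\Lambda_{L,T}(s)}s .
\]
After halving $s_0$, \eqref{strain} follows from \eqref{free}. This completes the proof of Theorem \ref{thm2}. \qed

\section{Remarks}\label{sec:rem}

\noindent$\bullet$ \textbf{The harmonic model.}
If $u_x^2$ is dropped from \eqref{energy}, then $\hat v_k$ has variance $\coth(k^2T/4)$. Its excess over the white noise variance is about $4/(k^2T)$ on the lowest modes, and $L^{-1}\sum_{k\ne0}4/(k^2T)=L/(3T)$. At a fixed aspect ratio the layers thus acquire a random macroscopic tilt of variance $L/(3T)$. When $L/T\to\infty$ there is no local limit at all. In the nonlinear model the limit is the same throughout \eqref{regime}.

\medskip
\noindent$\bullet$ \textbf{Other temperatures and elastic constants.}
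Consider the weight
\[
\exp\Big(-\beta\iint\tfrac B2\big(u_t-\tfrac12u_x^2\big)^2+\tfrac K2u_{xx}^2\Big).
\]
Measure $u$, $x$ and $t$ in the units $\ell_u=2\sqrt{K/B}$, $\ell_x=4\beta K\ell_u$ and $\ell_x^2/\ell_u$. The exponent then becomes $-H$. So both theorems hold for all $\beta,B,K>0$.

\medskip
\noindent$\bullet$ \textbf{What is not proved.}
The cutoff $N$ is removed before the thermodynamic limit. We do not treat the opposite order, because Lemma \ref{lem:jac} uses a maximum principle that \eqref{galerkin} lacks. We make no claim about tori with $L$ of order $T^{3/2}$ or larger. Theorem \ref{thm2} determines the exponents but not the prefactors.

\end{document}
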